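\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\pen}{{\rm pen}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\sd}{{\rm sd}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{The Price of Tractability in Pattern Recovery: A Unified Lower Bound
for All Linear and Semidefinite Penalties}
\author{Claude}
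\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many observations penalized estimation needs to recover a
pattern when the penalty must be expressible by a linear or semidefinite
program of a given size. For patterns formed by products of hidden signs, we
show that one family of gauges is essentially the best: every relaxation of
size $M$ contains, up to slight shrinkage and a random symmetry, each point
of the moment (sum-of-squares) relaxation of level about
$\log M\,(\log\log M)^2$. This gives lower bounds on the sample size that
hold for all such penalties and use no hardness conjecture. Under Gaussian
design, a suitable polyhedral gauge identifies a rank-one sign tensor of
order $k\ge3$ and side length $d$ from $3d$ observations, whereas every
penalty of size $\exp(d^c)$ needs almost $d^{k/2}$. There are also families
of sign vectors in $\R^p$ which can be identified from a number of
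observations that is an arbitrarily small power of $p$, but for which every
penalty of size $\exp(p^c)$ needs almost $p/2$, as does the supremum norm.
Finally, we obtain the nearly optimal bound $\exp(cd/\log^2d)$ for the size
of semidefinite descriptions of the cut polytope and of relaxations that
beat a random assignment for Max-3-XOR.
\end{abstract}

\section{Introduction} \label{sec:intro}

Suppose that data arise from the linear model
$$
y = X\beta+\varepsilon
$$
with design $X\in\R^{n\times p}$ and noise $\varepsilon$, and that $\beta$
is known to display one of a given collection of structures, or patterns.
Such knowledge is commonly exploited by adding a convex penalty to the
least-squares criterion, as with the LASSO, SLOPE or the supremum norm.
\citet{GSST} attach patterns to an arbitrary polyhedral gauge and isolate
the condition that governs their recovery. The pattern of $\beta$ is
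\emph{accessible} if $\beta$ minimizes the gauge among all $b$ with
$Xb=X\beta$. If it is not, neither the penalized estimator nor a thresholded
version of it can have the right pattern. If it is, and solutions are
unique, thresholding succeeds once the noise is small.

This leaves the gauge to be chosen. Statistically, the natural candidate has
the convex hull of the admissible vectors as its unit ball. For a symmetric
family, it needs a number of Gaussian observations that is logarithmic in
the number of patterns \citep{CRPW}. But the estimator must also be
computed, and the penalties used in practice are those with a short linear
or semidefinite formulation. \citet{CRPW} and \citet{CJ} observed for
particular relaxations that cheaper penalties require more data. How much
data the \emph{best} cheap penalty requires is a harder question, because
auxiliary variables can shorten a description exponentially. Lower bounds
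have been proven for combinations of given norms \citep{OJFEH,MHWG} and for
the moment, or sum-of-squares, hierarchy \citep{Gri,Sch,HKPRSS,PR}. They do
not exclude that some other small program does much better.

In this article, we exclude this for all patterns whose components are
products of $k$ out of $d$ hidden signs. The class covers cut matrices,
rank-one sign tensors and codes with sparse generator matrices. Our main
result is geometric. A convex set of size $M$ that contains the patterns
must also contain most symmetric copies of every point of a slightly
shrunken moment relaxation, of level nearly linear in $\log M$.

The closest earlier work is that of \citet{LRS}. They prove that, for
worst-case constraint satisfaction, semidefinite programs of polynomial size
are no stronger than a bounded level of the hierarchy. Their argument hides
a small hard instance among many variables, so that it does not apply to
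random data such as a Gaussian design. It reaches the size
$d^{c\log d/\log\log d}$ for approximate relaxations and the size
$\exp(d^c)$, with a small exponent $c$, for exact descriptions of the cut
polytope. We obtain $\exp(cd/\log^2 d)$ in both cases, while size
$\exp(O(d))$ always suffices. For linear programs, \citet{KMR} reach
$\exp(d^c)$ in the worst case and \citet{BR} treat random constraints.
\citet{SP} bound Gaussian widths of approximations of the semidefinite cone
by small blocks. We know of no earlier bound of the present kind for general
semidefinite programs and random data.

Turning to estimation, we show that whenever a penalty of size $M$
identifies typical patterns from $n$ Gaussian observations, the moment gauge
estimates all of them, to any fixed accuracy, from a constant multiple of
$n$ plus a logarithmic term. Two gaps follow. For rank-one tensors, no
tractable penalty improves on the exponent in $d^{k/2}$, which \citet{MHWG}
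attain for even $k$ by unfolding the tensor into a square matrix. For
suitable codes, we find the exact threshold $p/2$ for the whole class of
tractable penalties, although far fewer observations suffice for an
intractable one.

Section~\ref{sec:setting} fixes the setting. Section~\ref{sec:size} defines
the size of a penalty and states the main result. Gaussian designs are the
subject of Section~\ref{sec:recovery}, and sampling designs and cut matrices
that of Section~\ref{sec:sampling}. Section~\ref{sec:concl} discusses the
scope of the results. Appendix~\ref{app:facts} gathers auxiliary facts, and
the proofs are in Appendix~\ref{app:proofs}.

\section{Setting and Notation} \label{sec:setting}

A \emph{penalty} is a convex function $\pen:\R^p\to\R$ that does not depend
on $X$. It defines the estimators minimizing
$\frac12\|y-Xb\|_2^2+\lambda\pen(b)$. We call $\beta$ \emph{identifiable}
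with respect to $X$ and $\pen$ if
$$
Xb=X\beta,\ b\neq\beta \quad\Longrightarrow\quad \pen(b)>\pen(\beta).
$$
For a polyhedral gauge whose estimator is unique for all $y$, this is the
same as accessibility of the pattern of $\beta$ \citep{GSST}. If it fails,
some other vector is at least as good as $\beta$ in the penalized criterion,
whatever $y$ and $\lambda$ may be.

Let $\Omega=\{-1,1\}^d$ and $x^S=\prod_{i\in S}x_i$ for
$S\subseteq[d]=\{1,\dots,d\}$. Given $k\ge2$ and a family $H$ of $p$
distinct $k$-element subsets of $[d]$, our patterns are the vectors
$$
\beta(x)=(x^S)_{S\in H}\in\{-1,1\}^p,\qquad x\in\Omega .
$$
When $H$ consists of all $k$-element subsets, these are the off-diagonal
parts of the rank-one tensors $x^{\otimes k}$, which we call \emph{rank-one
sign tensors}. With $\circ$ denoting the componentwise product, we have
$\beta(x\circ z)=\beta(x)\circ\beta(z)$. Set
$K_\infty=\conv\{\beta(x):x\in\Omega\}$. This polytope contains the unit
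$\ell_1$-ball: for $\|b\|_1\le1$, the function $1+b'\beta(x)$ is a density
under which $\beta(x)$ has mean $b$. We refer to the polyhedral gauge with
unit ball $K_\infty$ as the \emph{ideal gauge}.

A random $x$ is always uniform on $\Omega$ and independent of everything
else. A \emph{Gaussian design} has independent $\mathcal N(0,1)$ entries.
For a standard normal $g\in\R^p$, the Gaussian width of a set $K$ is
$w(K)=\E\sup_{b\in K}g'b$. Every vector- or matrix-valued function on
$\Omega$ has an expansion $F(x)=\sum_U\hat F(U)x^U$, and its degree is the
largest $|U|$ with $\hat F(U)\ne0$. We put
$\|F\|_{L^q}=(\E\|F(x)\|_{\rm F}^q)^{1/q}$, using the Frobenius norm. The
noise operator is
$$
T_sF(x)=\sum_Ue^{-s|U|}\hat F(U)x^U=\E_\xi F(x\circ\xi),\qquad s\ge0,
$$
where $\xi$ consists of independent signs with mean $e^{-s}$. Finally,
$\preceq$ is the semidefinite order, $\I$ is the identity matrix, and $C$
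stands for absolute constants.

\section{The Size of a Penalty and Its Connection to Moment Gauges}
\label{sec:size}

\begin{definition}[Size]
A convex set $Q\subseteq\R^p$ has \emph{size} $M$ if
$$
Q=\{b: A(b,u)\succeq0\text{ for some }u\},
$$
where $u$ is a vector of auxiliary variables and $A$ is an affine map into
the symmetric $M\times M$ matrices. A penalty has size $M$ if its epigraph
has size $M$.
\end{definition}

No symmetry is assumed, and the coefficients of $A$ are arbitrary real
numbers. Diagonal $A$ corresponds to a linear program with $M$ inequalities.

\begin{example}[Sizes of common penalties]
The $\ell_1$-norm and the supremum norm have size $O(p)$. The sorted
$\ell_1$-norm has size $O(p^2)$, although its unit ball may have $2^pp!$
facets. The generalized LASSO with $m$ penalized contrasts has size $O(m)$,
and the nuclear norm of $d\times d$ matrices has size $O(d)$.
\end{example}

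The next construction is the usual moment hierarchy on the cube.

\begin{definition}[Moment gauge]
Let $2D\ge k$. A \emph{moment sequence of level $D$} is a family
$(m_U)_{|U|\le2D}$ with $m_\varnothing=1$ for which the matrix
$(m_{U\triangle V})_{|U|,|V|\le D}$ is positive semidefinite. The set of all
vectors $(m_S)_{S\in H}$ arising in this way is denoted by $K_D$, and the
gauge with unit ball $K_D$ is the \emph{moment gauge of level $D$}.
\end{definition}

The $2\times2$ minors show that $|m_U|\le1$, so that
$K_\infty\subseteq K_D\subseteq[-1,1]^p$. The set $K_D$ has size at most
$(d+1)^D$ and is invariant under the maps $v\mapsto\beta(x)\circ v$. A small
program can of course cut off any single point of $K_D\setminus K_\infty$.
Our main result says that it cannot cut deeply into a sizeable part of any
orbit.

\begin{theorem} \label{thm:main}
Let $Q$ be a convex set of size $M$ that contains all $\beta(x)$, and let
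$\gamma,\delta\in(0,1/2]$. Suppose that
$$
D\ge C\,(k/\gamma)^2L\log^2L,\qquad\text{where }
L=\log\frac{2kpM}{\gamma\delta}.
$$
Then, for every $v\in K_D$,
$$
\P_x\big((1-\gamma)\,\beta(x)\circ v\in Q\big)\ge1-\delta .
$$
\end{theorem}

For fixed $k$, $\gamma$ and $\delta$, the level is optimal up to the factor
$\log^2L$. Indeed, the proof of Corollary~\ref{cor:cut} provides a set of
size $\exp(O(d))$ for which the conclusion fails at a level proportional
to~$d$.

Theorem~\ref{thm:main} rests on the following statement, in which $d$ does
not appear. After a little noise, every bounded positive semidefinite
function is extremely close to a square of low degree.

\begin{proposition} \label{prop:square}
Let $F$ map $\Omega$ to symmetric $M\times M$ matrices with
$0\preceq F\preceq\I$. Let $\tau,\delta\in(0,1]$ and
$L=\log(8M/(\tau\delta))$. There is a matrix-valued function $P$ with $M$
rows and of degree at most $C\tau^{-2}L\log^2L$ such that
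$$
\|T_\tau F-PP'\|_{L^2}\le\delta .
$$
\end{proposition}

The decisive feature is that the degree is polylogarithmic in $1/\delta$.
The starting point of the proof is the classical iteration $A\mapsto A-A^2$,
which writes a positive operator as a series of squares \citep{RN}. We
interlace it with noise. The square $(T_tF)^2$ is close to a square of low
degree, and the remainder $T_tF-(T_tF)^2$ lies between $0$ and $\I/4$.
Repeating this $O(L)$ times already gives a degree polynomial in $L$. To
reach $L\log^2L$, we inspect each square at dyadic times and return its
high-degree part, which is again positive semidefinite, to the remainder.

\section{Pattern Recovery under Gaussian Design: Ideal and Tractable
Penalties} \label{sec:recovery}

Throughout this section, $X$ is a Gaussian design. The benchmark is the
following version of a bound of \citet{CRPW} for vertex-transitive
polytopes.

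\begin{proposition} \label{prop:ideal}
If $n\ge3d$, each $\beta(x)$ is identifiable with respect to the ideal gauge
with probability at least $1-4e^{-d/24}$.
\end{proposition}

For penalties of bounded size, the role of $d$ is taken over by
$$
s_D=w(K_D)^2/p .
$$

\begin{theorem}[Optimality of the moment gauge] \label{thm:optimal}
\leavevmode
\begin{enumerate}
\item Let $\pen$ have size $M$, let $\delta\in(0,1/2]$,
$L=\log(2kdpM/\delta)$ and $D\ge Ck^2L\log^2L$. If $n\le s_D/256-CL$, then
$$
\P_{x,X}\big(\beta(x)\text{ is identifiable with respect to $X$ and }\pen\big)
\le2\delta .
$$
\item For any $D\ge k/2$, let $\hat\beta(x)$ minimize the moment gauge of
level $D$ subject to $Xb=X\beta(x)$. Then
$$
\E_X\max_{x\in\Omega}\frac{\|\hat\beta(x)-\beta(x)\|_2}{\|\beta(x)\|_2}
\le C\sqrt{s_D/n}.
$$
\end{enumerate}
\end{theorem}

In the first part, the penalty may take different values on different
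patterns, and it may give up on most of them. A lower bound for a single
explicit relaxation therefore applies to every penalty of the corresponding
size.

\subsection*{The gap between ideal and tractable penalties}

Combining Theorem~\ref{thm:optimal} with the lower bound of \citet{HKPRSS}
for the hierarchy on the sphere gives our first gap.

\begin{theorem}[Rank-one tensors] \label{thm:tensor}
Let the patterns be the rank-one sign tensors of fixed order $k\ge3$. For
every $\gamma\in(0,1)$ there is $c>0$ such that the following holds for
large $d$. If $\pen$ has size at most $\exp(d^c)$ and $n\le d^{k/2-\gamma}$,
then $\beta(x)$ is identifiable with probability at most $2/d$.
\end{theorem}

For even $k$, the exponent matches the second part of
Theorem~\ref{thm:optimal}. To see this, place each $g_S$ at one position
$(U,V)$ with $U\cup V=S$ of a matrix $B$ indexed by $k/2$-element sets. Then
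$g'v\le d^{k/2}\|B\|$ on $K_{k/2}$, and the operator norm satisfies
$\E\|B\|\le2d^{k/4}$. Hence $s_{k/2}=O(d^{k/2})$.

The gap can be much wider. The descent cone of the supremum norm at a sign
vector is an orthant, so this norm identifies any sign vector from
$(1/2+o(1))p$ observations. It uses no knowledge of the family of patterns.
For suitable families, no tractable penalty does better.

\begin{theorem}[An exact threshold] \label{thm:half}
For every $\gamma\in(0,1/2)$ there is $c>0$ such that the following holds
for large $p$ and each of the two choices
$$
d=\lfloor\gamma p\rfloor,\ \ M=\exp(cp/\log^2p)
\qquad\text{and}\qquad
d=\lfloor p^\gamma\rfloor,\ \ M=\exp(p^c).
$$
There is a family $H$ of $p$ subsets of $[d]$ of equal cardinality such
that, for every penalty of size at most $M$ and every $n\le(1/2-\gamma)p$,
the vector $\beta(x)$ is identifiable with probability at most $\gamma$.
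\end{theorem}

By Proposition~\ref{prop:ideal}, the ideal gauge needs only $3\gamma p$ and
$3p^\gamma$ observations, respectively.

\section{Sampling Designs and the Size of the Cut Polytope}
\label{sec:sampling}

Theorem~\ref{thm:main} does not involve the design. If the rows of $X$ pick
random entries, as in tensor completion, it shows that a tractable
relaxation fits pure noise.

\begin{corollary} \label{cor:sampling}
Fix $k\ge3$, $a\in(1,k/2)$ and $\gamma\in(0,1/2]$. There is $c>0$ such that
the following holds for large $d$. Let $n\ge d$ be such that
$r=d(d/n)^{1/(a-1)}\ge d^\gamma$. Let $Q$ have size at most
$\exp(cr/\log^2r)$ and contain all rank-one sign tensors of order $k$. Draw
$k$-element sets $S_1,\dots,S_n$ and signs $\sigma_1,\dots,\sigma_n$
uniformly and independently. With probability at least $1-\gamma$, some
$b\in Q$ satisfies $b_{S_i}=(1-\gamma)\sigma_i$ for all $i$.
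\end{corollary}

Taking $a$ near $k/2$ covers all $n\le d^{k/2-\eta}$ with fixed $\eta>0$.
For $k=3$ this is sharp, as a relaxation of polynomial size has vanishing
Rademacher complexity once $n$ exceeds $d^{3/2}$ by logarithmic factors
\citep{BM}.

Now take $k=3$ and let $n$ be a large multiple of $d$. With high
probability, no $x$ satisfies more than a fraction $1/2+\gamma$ of the
equations $x^{S_i}=\sigma_i$, while $Q$ reports at least $1-\gamma/2$. Hence
semidefinite relaxations of size $\exp(cd/\log^2d)$ cannot improve on the
ratio $1/2$ for Max-3-XOR by a constant. Writing each equation as four
clauses gives the same for the ratio $7/8$ and Max-3-SAT.

Our last statement concerns the ideal gauge for cut matrices. Its unit ball
is the cut polytope, that is, $K_\infty$ for the family of all pairs.

\begin{corollary} \label{cor:cut}
For an absolute constant $c>0$ and large $d$, the cut polytope on $d$
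vertices has no description of size smaller than $\exp(cd/\log^2d)$.
\end{corollary}

\section{Conclusion} \label{sec:concl}

Accessibility tells when a given gauge can recover a pattern. We have
described what can be achieved by optimizing over all gauges, and indeed
over all convex penalties, with a linear or semidefinite description of a
given size. For products of hidden signs, the answer is governed by the
moment hierarchy, and it can be very far from what the ideal gauge achieves.

Two restrictions should be kept in mind. The bounds concern penalties chosen
before $X$ is seen, and they make no claim about arbitrary algorithms. Also,
the upper bound in Theorem~\ref{thm:optimal} is for approximate and not for
exact recovery. It remains open whether the factor $\log^2L$ in
Theorem~\ref{thm:main} can be removed, and whether a similar result holds
for matrices that are both sparse and of low rank.

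\appendix

\section{Appendix -- Facts about cones, noise and moment sequences}
\label{app:facts}

The descent cone of $\pen$ at $\beta$ is
$\mD=\{t(b-\beta):t\ge0,\ \pen(b)\le\pen(\beta)\}$. If $\Pi$ is the
projection onto its closure and $\mD^\circ$ is its polar cone, its
statistical dimension is
$$
\sd(\mD)=\E\|\Pi g\|_2^2=\E\,\dist(g,\mD^\circ)^2=p-\E\,\dist(g,\mD)^2 .
$$
Besides standard concentration inequalities, we use three published results.

\begin{itemize}
\item[(F1)] \citep[Theorem 7.1]{ALMT} Let $X$ be a Gaussian design, $t>0$
and $q=4\exp(-t^2/(8\,\sd(\mD)+8t))$. Then $\beta$ is identifiable with
probability at most $q$ if $n\le\sd(\mD)-t$, and with probability at least
$1-q$ if $n\ge\sd(\mD)+t$.

\item[(F2)] \citep[the $M^*$ bound]{Ver} For a Gaussian design and bounded
$K$, we have $\E\,{\rm diam}(K\cap\ker X)\le Cw(K)/\sqrt n$.

\item[(F3)] (\citealp{HKPRSS}; see also \citealp{PR}) For $k\ge3$ and
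$\gamma>0$ there is $c>0$ such that, for large $d$ and a tensor
$G\in(\R^d)^{\otimes k}$ with independent $\mathcal N(0,1)$ entries,
$$
\E_G\max_{\pE}\ \pE\langle G,z^{\otimes k}\rangle\ge d^{k/4-\gamma}.
$$
The maximum is over linear functionals $\pE$ on polynomials in $z\in\R^d$ of
degree at most $d^c$ which satisfy $\pE1=1$, $\pE f^2\ge0$ and
$\pE[(\|z\|_2^2-1)f]=0$ whenever these are defined.
\end{itemize}
Fact (F3) is needed only for Theorem~\ref{thm:tensor}.

\medskip

For $\alpha\subseteq[d]$, let
$\partial_\alpha F=\sum_{U\supseteq\alpha}\hat F(U)x^{U\setminus\alpha}$.
For $F$ with values in the symmetric matrices, $s>0$ and $\nu\ge0$, define
the positive semidefinite functions
$$
\Phi^s_\nu(F)=(1-e^{-2s})^\nu\sum_{|\alpha|=\nu}(T_s\partial_\alpha F)^2 .
$$

\begin{lemma} \label{lem:split}
With $\pi=1/(1+e^{-2s})\ge1/2$, we have
$$
T_s(F^2)=\sum_{\nu\ge0}\Phi^s_\nu(F)
\qquad\text{and}\qquad
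T_s\Phi^s_\kappa(F)=\sum_{\nu\ge\kappa}\binom\nu\kappa
\pi^\kappa(1-\pi)^{\nu-\kappa}\,\Phi^{2s}_\nu(F).
$$
\end{lemma}

\begin{proof}
Put $a=1-e^{-2s}$ and write $\xi_i=e^{-s}+\sqrt a\,\eta_i$, where the
$\eta_i$ are independent with mean zero and variance one. Then
$$
F(x\circ\xi)=\sum_\alpha\eta^\alpha a^{|\alpha|/2}x^\alpha\,
T_s\partial_\alpha F(x),
$$
and the first identity follows since the $\eta^\alpha$ are orthonormal.
Apply it to $T_s\partial_\alpha F$. Because
$\partial_\omega T_s=e^{-s|\omega|}T_s\partial_\omega$, and
$\partial_\omega\partial_\alpha=0$ if $\omega$ meets $\alpha$, we get
$$
T_s\big((T_s\partial_\alpha F)^2\big)=\sum_{\omega\cap\alpha=\varnothing}
(ae^{-2s})^{|\omega|}(T_{2s}\partial_{\alpha\cup\omega}F)^2 .
$$
Multiply by $a^\kappa$ and sum over $|\alpha|=\kappa$. The second identity
follows from $a+ae^{-2s}=1-e^{-4s}$.
\end{proof}

In the next lemma, the complex contraction estimate goes back to
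\citet{Wei}. Its combination with a conformal map is in the spirit of
\citet{EI}.

\begin{lemma} \label{lem:lens}
For every matrix-valued $R$, every $s>0$ and every integer $D\ge0$, there is
$P$ of degree at most $D$ with
$$
\|T_sR-P\|_{L^4}\le\frac{(\cosh s)^{-D}}{\cosh s-1}\,\|R\|_{L^4}.
$$
\end{lemma}

\begin{proof}
For complex $z$, let $N_zR=\sum_Uz^{|U|}\hat R(U)x^U$. We claim that $N_z$
is a contraction on $L^4$ if $|1-z^2|\le2(1-|z|^2)$. For vectors $a,b$ in a
complex Hilbert space with inner product $h$,
$$
\tfrac12\big(\|a+zb\|^4+\|a-zb\|^4\big)
=(\|a\|^2+|z|^2\|b\|^2)^2+2|z|^2|h|^2+2\,{\rm Re}(z^2h^2).
$$
Since $|z|\le1$ and $|h|\le\|a\|\|b\|$, this expression minus its value at
$z=1$ is at most $(2|1-z^2|-4(1-|z|^2))|h|^2\le0$. Applying this to one
coordinate at a time proves the claim.

On the unit disc, let $\psi(\omega)=\tanh\zeta$ with
$\zeta=\frac12{\rm artanh}\,\omega$. Then $|{\rm Im}\,\zeta|<\pi/4$, so
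$(1-|\psi|^2)/|1-\psi^2|=\cos(2\,{\rm Im}\,\zeta)>1/2$. Expand
$N_{\psi(\omega)}R=\sum_j\omega^jP_j$. Cauchy's estimate gives
$\|P_j\|_{L^4}\le\|R\|_{L^4}$. As $\psi$ has real coefficients and
$\psi(0)=0$, each $P_j$ is real and of degree at most $j$. Finally,
$\psi(1/\cosh s)=e^{-s}$, so $P=\sum_{j\le D}(\cosh s)^{-j}P_j$ has the
required property.
\end{proof}

The last lemma is due to \citet{Gri} and \citet{Sch}. We include the short
argument for the form we need.

\begin{lemma} \label{lem:xor}
Fix $k\ge3$ and $a\in(1,k/2)$. Let $S_1,\dots,S_N$ be independent uniform
$k$-element subsets of $[d]$, where $N\ge d$ and
$r=d(d/N)^{1/(a-1)}\to\infty$. There is $c=c(k,a)>0$ such that, with
probability tending to one, the sets are distinct and for all $k/2\le D\le cr$
and $\sigma\in\{-1,1\}^N$ some moment sequence of level $D$ has
$m_{S_i}=\sigma_i$ for all $i$.
\end{lemma}

\begin{proof}
Reveal the $kj\le d$ elements of $j$ given sets one by one. Each repeats an
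earlier element with conditional probability at most $kj/d$. The probability
that some $j$ sets produce at least $aj$ repetitions is thus at most
$$
(eN/j)^j\,2^{kj}(kj/d)^{aj}=\big(e2^kk^a(j/r)^{a-1}\big)^j .
$$
For a small $c_0>0$, the sum over $1\le j\le r_0=c_0r$ tends to zero.
Outside these events, the symmetric difference $S(T)$ of the sets $S_i$,
$i\in T$, satisfies $|S(T)|\ge(k-2a)|T|$ whenever $|T|\le r_0$. In
particular, the sets are distinct.

Let $D\le(k-2a)r_0/4$. Put $m_U=\prod_{i\in T}\sigma_i$ if $U=S(T)$ for some
$T$ with $|T|\le r_0/2$, which is then unique, and $m_U=0$ otherwise. Let
$U,V,W$ have at most $D$ elements, with $U\triangle V=S(T_1)$,
$V\triangle W=S(T_2)$ and $|T_1|,|T_2|\le r_0/2$. Then
$U\triangle W=S(T_1\triangle T_2)$ and
$|T_1\triangle T_2|\le2D/(k-2a)\le r_0/2$, so that
$m_{U\triangle W}=m_{U\triangle V}m_{V\triangle W}$. Hence
$(m_{U\triangle V})$ is block diagonal, and each block is the outer product
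of a sign vector with itself.
\end{proof}

\section{Appendix -- Proofs} \label{app:proofs}

\subsection{Proofs for Section~\ref{sec:size}}

\subsubsection*{Proof of Proposition~\ref{prop:square}}

\begin{proof}
Let $J=2^I\ge2$ be the smallest power of two with
$2^{1-J}\sqrt M\le\delta/2$, so that $J\le CL$. Put $t=\tau/(2J)$. The
argument has four steps.

\smallskip
1) \emph{Following one square.} Let $\nu_i=3i^22^i$ for $0\le i\le I$. Start
from $w_0(\nu)=\ind\{\nu=0\}$ and define, for $1\le i\le I$,
$$
\tilde w_i(\nu)=\E\,w_{i-1}\big({\rm Bin}(\nu,\pi_i)\big),\qquad
w_i(\nu)=\tilde w_i(\nu)\ind\{\nu\le\nu_i\},
$$
where $\pi_i\ge1/2$ is the number $\pi$ of Lemma~\ref{lem:split} for
$s=2^{i-1}t$. All these weights lie in $[0,1]$. For a function $A$ with
$0\preceq A\preceq\I$, set
$$
G_i(A)=\sum_\nu w_i(\nu)\Phi_\nu^{2^it}(A),\qquad
E_i(A)=\sum_{\nu>\nu_i}\tilde w_i(\nu)\Phi_\nu^{2^it}(A).
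$$
Then $G_0(A)=(T_tA)^2$, and the second identity of Lemma~\ref{lem:split}
gives
\begin{equation} \label{eq:step}
T_{2^{i-1}t}\,G_{i-1}(A)=G_i(A)+E_i(A).
\end{equation}
We have $\frac12-\nu_{i-1}/\nu_i=(2i-1)/(2i^2)\ge1/(2i)$. For $\nu>\nu_i$,
Hoeffding's inequality therefore yields
$$
\tilde w_i(\nu)\le\P\big({\rm Bin}(\nu,\pi_i)\le\nu_{i-1}\big)
\le e^{-\nu_i/(2i^2)}\le4^{-2^i}.
$$
Since $\sum_\nu\Phi^s_\nu(A)=T_s(A^2)\preceq\I$, it follows that
\begin{equation} \label{eq:small}
0\preceq G_i(A)\preceq\I\qquad\text{and}\qquad
0\preceq E_i(A)\preceq4^{-2^i}\,\I .
\end{equation}

\smallskip
2) \emph{The remainders.} Let $F_0=F$ and, for $1\le l\le J$,
\begin{equation} \label{eq:pool}
F_l=2\big(T_tF_{l-1}-(T_tF_{l-1})^2\big)
+\sum_{i\ge1:\,2^i\le l}2^{2^i}E_i(F_{l-2^i}).
\end{equation}
By induction, $0\preceq F_l\preceq\I$. Indeed, the first term lies between
$0$ and $\I/2$. So does the second, by \eqref{eq:small} and
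$\sum_{i\ge1}2^{-2^i}<1/2$.

\smallskip
3) \emph{The decomposition.} Write $V_l=T_{\tau-lt}$ for $0\le l\le2J$.
Apply $2^{-l}V_l$ to \eqref{eq:pool} and sum over $1\le l\le J$. The sum
telescopes to
$$
T_\tau F=2^{-J}V_JF_J+\sum_j2^{-j}V_{j+1}G_0(F_j)
-\sum_{j+2^i\le J}2^{-j}V_{j+2^i}E_i(F_j),
$$
where, here and below, $0\le j<J$ and $1\le i\le I$. By \eqref{eq:step},
$$
V_{j+1}G_0(F_j)=V_{j+J}G_I(F_j)+\sum_iV_{j+2^i}E_i(F_j).
$$
Consequently,
\begin{equation} \label{eq:decomp}
T_\tau F=\sum_j2^{-j}V_{j+J}G_I(F_j)+W,\qquad
W=2^{-J}V_JF_J+\sum_{j+2^i>J}2^{-j}V_{j+2^i}E_i(F_j).
\end{equation}
For fixed $i$, the numbers $2^{-j}$ with $j>J-2^i$ add up to at most
$2^{2^i-J}$. Thus \eqref{eq:small} gives $0\preceq W\preceq2^{1-J}\I$, and
$\|W\|_{L^2}\le\delta/2$.

\smallskip
4) \emph{Truncating the degree.} We have $G_I(F_j)=R_jR_j'$ with
$R_j=T_{\tau/4}\tilde R_j$, where $\tilde R_j$ is the row of blocks
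$$
w_I(|\alpha|)^{1/2}(1-e^{-\tau})^{|\alpha|/2}\,T_{\tau/4}\partial_\alpha F_j,
\qquad|\alpha|\le\nu_I .
$$
By \eqref{eq:small}, $\|R_j\|_{L^4}\le\sqrt M$. Since
$1-e^{-\tau}\le2(1-e^{-\tau/2})$, we also have
$$
\tilde R_j\tilde R_j'\preceq2^{\nu_I}\sum_\nu\Phi_\nu^{\tau/4}(F_j)
\preceq2^{\nu_I}\I .
$$
Now $\nu_I=3I^2J\le CL\log^2L$ and $\cosh(\tau/4)\ge1+\tau^2/32$.
Lemma~\ref{lem:lens}, applied to $\tilde R_j$, provides $P_j$ of degree at
most $C\tau^{-2}L\log^2L$ with $\|R_j-P_j\|_{L^4}\le\delta/(12\sqrt M)$. By
H\"older's inequality,
$$
\|R_jR_j'-P_jP_j'\|_{L^2}
\le\|R_j-P_j\|_{L^4}\big(\|R_j\|_{L^4}+\|P_j\|_{L^4}\big)\le\delta/4 .
$$
In view of \eqref{eq:decomp}, the function $\sum_j2^{-j}V_{j+J}(P_jP_j')$ is
within $\delta$ of $T_\tau F$ in $L^2$. It is a non-negative combination of
the functions $P_j(x\circ\xi)P_j(x\circ\xi)'$, $\xi\in\Omega$. Placing the
weighted matrices $P_j(x\circ\xi)$ side by side writes it as $PP'$.
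\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:main}}

The normalization in the first step is a variant of the rescaling of
\citet{BDP}, which is also used by \citet{LRS}.

\begin{proof}
1) Let $A$ describe $Q$. For each $x$, pick $u(x)$ with
$F(x)=A(\beta(x),u(x))\succeq0$. Only linear combinations of the matrices
$F(x)$ will occur, so we may restrict them to the sum of their ranges, of
dimension $M_0\le M$. If $M_0=0$, then $Q$ contains the affine hull of the
patterns, which is $\R^p$. Otherwise, choose a distribution $\mu$ on
$\Omega$ maximizing the determinant of $\bar F=\E_\mu F$. The first-order
condition reads $\tr(\bar F^{-1}F(x))\le M_0$ for all $x$. After a
congruence, which does not affect positive semidefiniteness, we have
$\bar F=\I/M_0$ and hence $0\preceq F\preceq\I$. Let
$\bar\beta=\E_\mu\beta$.

\smallskip
2) Let $m$ be a moment sequence of level $D$ defining $v$, and let
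$\Lambda f=\sum_{|U|\le2D}m_U\hat f(U)x^U$. This operator has three
properties.
\begin{itemize}
\item It is a contraction on $L^2$, because $|m_U|\le1$.
\item Since $m_\varnothing=1$, the value $\Lambda T_\tau f(x)$ is an affine
combination of the values of $f$, with weights not depending on $f$.
\item If $P$ has degree at most $D$, then for every $x$
$$
\Lambda(PP')(x)=\sum_{U,V}m_{U\triangle V}\,
\big(x^U\hat P(U)\big)\big(x^V\hat P(V)\big)'\succeq0 .
$$
\end{itemize}

\smallskip
3) Apply Proposition~\ref{prop:square} with $\tau=\gamma/(2k)$ and accuracy
$\gamma\delta/(4pM)$. The resulting $P$ has degree at most $D$. Put
$$
a(x)=M_0\,\big\|\Lambda(T_\tau F-PP')(x)\big\|_{\rm F}.
$$
The first property gives $\E\,a(x)\le\gamma\delta/(4p)$, so that
$a(x)\le\gamma/(4p)$ with probability at least $1-\delta$. Fix such an $x$
and write $a=a(x)$. The third property gives
$\Lambda T_\tau F(x)+a\bar F\succeq0$. Moreover,
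$\Lambda T_\tau\beta(x)=e^{-\gamma/2}\beta(x)\circ v$. As $A$ is affine, the
second property shows that
$$
q=\frac{e^{-\gamma/2}\beta(x)\circ v+a\bar\beta}{1+a}\in Q,
$$
with auxiliary variable $(\Lambda T_\tau u(x)+a\E_\mu u)/(1+a)$. The points
$0$ and $-\bar\beta/p$ lie in the unit $\ell_1$-ball and hence in $Q$. By
convexity,
$$
e^{-\gamma/2}\beta(x)\circ v=(1+a)q+ap\,(-\bar\beta/p)
\in(1+a+ap)\,Q\subseteq(1+\gamma/2)\,Q .
$$
The claim follows from $e^{-\gamma/2}/(1+\gamma/2)\ge1-\gamma$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:recovery}}

We write $\mD_x$ for the descent cone of the penalty at $\beta(x)$.

\subsubsection*{Proof of Proposition~\ref{prop:ideal}}

\begin{proof}
The cones $\mD_x^\circ$ are the normal cones of $K_\infty$ at its vertices.
They cover $\R^p$ and are congruent, so each has Gaussian measure at least
$2^{-d}$. By Gaussian concentration, the $1$-Lipschitz function
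$\dist(g,\mD_x^\circ)$ has mean at most $\sqrt{2d\log2}$ and variance at
most one. Hence $\sd(\mD_x)\le2d$, and (F1) applies with $t=d$.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:optimal}}

The following lemma deals with penalties that are not constant on the
patterns.

\begin{lemma} \label{lem:cover}
Let $\pen$ have size $M$, let $\delta\in(0,1/2]$ and
$J=\lceil d/\delta\rceil$. There are a compact convex set
$Q\subseteq[-1,1]^p$ and points $z_1,\dots,z_J\in\Omega$ with the following
properties. First, $Q-\beta(x)\subseteq\mD_x$ with probability at least
$1-\delta$. Second, $\bar Q=\conv\bigcup_j\beta(z_j)\circ Q$ contains all
patterns and has size $J(M+2p)+2p+2$.
\end{lemma}

\begin{proof}
Let $t$ be a $\delta$-quantile of $\pen(\beta(x))$ and put
$Q=\{b\in[-1,1]^p:\pen(b)\le t\}$. The first property holds whenever
$\pen(\beta(x))\ge t$. The set $\{x:\beta(x)\in Q\}$ has probability at
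least $\delta$. On average, $J$ random translates of it miss at most
$2^de^{-\delta J}<1$ points, so some $J$ translates cover $\Omega$. This
determines the $z_j$.

Let $\{\pen\le t\}$ be described by $A_0+A_1(b,u)\succeq0$ with $A_1$
linear. Then $\bar Q$ is described by
$$
b=\sum_j\beta(z_j)\circ b_j,\quad\sum_j\lambda_j=1,\quad
\|b_j\|_\infty\le\lambda_j,\quad\lambda_jA_0+A_1(b_j,u_j)\succeq0,
$$
which has the stated size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
1) Take $Q$ and $\bar Q$ from Lemma~\ref{lem:cover}, and let $h_K$ denote
the support function of $K$. Given $g$, apply Theorem~\ref{thm:main}, with
both parameters equal to $1/2$, to $\bar Q$ and a maximizer of $g'v$ over
$K_D$. Since $h_{\bar Q}\ge0$, this gives
$\E_xh_{\bar Q}(\beta(x)\circ g)\ge h_{K_D}(g)/4$. The vector
$\beta(x)\circ g$ is standard normal, so $w(\bar Q)\ge w(K_D)/4$.

Next, $h_{\bar Q}(g)=\max_jh_Q(\beta(z_j)\circ g)$ is a maximum of $J$
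functions that are $\sqrt p$-Lipschitz and have mean $w(Q)$. Hence
$w(\bar Q)\le w(Q)+\sqrt{2p\log J}$. If $Q-\beta(x)\subseteq\mD_x$, then
$w(Q)\le2\sqrt{p\,\sd(\mD_x)}$, because all points of $Q-\beta(x)$ have
length at most $2\sqrt p$. For such $x$ we obtain
$\sqrt{s_D}/4\le2\sqrt{\sd(\mD_x)}+\sqrt{2\log J}$, and so
$$
\sd(\mD_x)\ge s_D/128-L/2\ge2n+48\log(4/\delta)
$$
if $C$ is large enough. By (F1) with $t=\sd(\mD_x)/2$, the vector $\beta(x)$
is identifiable with probability at most $4\exp(-\sd(\mD_x)/48)\le\delta$.
The remaining $x$ have probability at most $\delta$.

\smallskip
2) We have $\hat\beta(x)\in K_D$, so that $\hat\beta(x)-\beta(x)$ lies in
$(K_D-K_D)\cap\ker X$. Now use (F2).
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:tensor}}

\begin{proof}
We transfer (F3) from the sphere to the cube. For a small $c>0$, set
$D=\lceil d^{2c}\rceil$, $h=\lceil10D\log d\rceil$, $\ell=6hD$ and
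$\theta^2=1/(4\ell)$. Then $2\ell\le d^{5c}$ for large $d$. Let $\pE$ be a
maximizer in (F3), applied with $\gamma/4$. If $c$ is small enough, $\pE$ is
defined up to degree $2\ell$. Let $O$ be an independent uniformly
distributed orthogonal matrix, and put $\zeta=Oz$ and
$\xi=\theta\sqrt d\,\zeta$.

\smallskip
1) Let $\xi^a$ be a monomial of total degree $|a|\le\ell$. The polynomial
$\E_O\,\xi^{2a}$ is a multiple of $\|z\|_2^{2|a|}$. Moments of the uniform
distribution on the sphere of radius $\sqrt d$ are at most the Gaussian
ones, so the factor is at most $(\theta^2|a|)^{|a|}$. By the Cauchy--Schwarz
inequality,
\begin{equation} \label{eq:mono}
\E_O|\pE\xi^a|\le(\E_O\pE\xi^{2a})^{1/2}\le2^{-|a|}.
\end{equation}

\smallskip
2) Let $q$ be the Taylor polynomial of $\sqrt{1-s^2}$ of degree $2h$. The
absolute values of its coefficients sum to at most $2$. Thus
$s^2+q(s)^2=1+\rho(s)$, where $\rho$ has only terms of degree in $(2h,4h]$
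and absolute coefficient sum at most $4$. With independent uniform signs
$\eta_i$, put $Y_i=\xi_i+q(\xi_i)\eta_i$. The matrix with entries
$$
\pE\,\E_\eta[Y^UY^V]=\pE\Big[\xi^{U\triangle V}
\prod_{i\in U\cap V}(1+\rho(\xi_i))\Big],\qquad|U|,|V|\le D,
$$
is positive semidefinite. Let $\Delta$ be the sum of the absolute
differences between these entries and $\pE\xi^{U\triangle V}$. By
\eqref{eq:mono},
$$
\E_O\Delta\le(d+1)^{2D}5^D4^{-h}\le d^{-2k}.
$$
Since $(\pE\xi^{U\triangle V})+\Delta\I\succeq0$, the numbers
$m_U=\pE\xi^U/(1+\Delta)$ for $U\ne\varnothing$ define a moment sequence of
level $D$.

\smallskip
3) The tensor $\tilde G=O^{\otimes k}G$ has independent $\mathcal N(0,1)$
entries, and
$$
\langle G,z^{\otimes k}\rangle=\langle\tilde G,\zeta^{\otimes k}\rangle
=\sqrt{k!}\,\sum_{|S|=k}g_S\zeta^S+R(\zeta).
$$
Here $g$ is standard normal and $R$ collects the terms with a repeated
index. Group these terms by the first pair of positions carrying equal
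indices. Each of the $\binom k2$ groups has the form
$\sum_i\zeta_i^2\,(\zeta^{\otimes k_1})'B_i\,\zeta^{\otimes k_2}$ with
$k_1+k_2=k-2$ and $k_1,k_2\le(k-1)/2$. The entries of $B_i$ are independent
and either standard normal or zero. For vectors $u_1,u_2$, the form
$\|B_i\|(\|u_1\|_2^2+\|u_2\|_2^2)/2-u_1'B_iu_2$ is a sum of squares. Hence
$\pE$ assigns to each group at most $\max_i\|B_i\|$, which has expectation
at most $Cd^{(k-1)/4}$.

Therefore $Z=\sum_Sg_S\pE\zeta^S$ satisfies $\E Z\ge c_kd^{(k-\gamma)/4}$
for large $d$, where $c_k>0$ depends only on $k$. Also $|Z|\le\|g\|_1$, so
that $\E Z^2\le d^{2k}$ and
$$
\E\frac{Z}{1+\Delta}\ge\E Z-(\E Z^2\,\E\Delta)^{1/2}\ge\E Z-1 .
$$

\smallskip
4) We have $\sum_Sg_Sm_S=(\theta^2d)^{k/2}Z/(1+\Delta)$ and $p\le d^k$. For
small $c$ and large $d$, it follows that
$$
s_D\ge\theta^{2k}(\E Z-1)^2\ge d^{k/2-3\gamma/4}.
$$
Theorem~\ref{thm:optimal} with $\delta=1/d$ and $L=O(d^c)$ completes the
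proof.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:half}}

\begin{proof}
1) We use Lemma~\ref{lem:xor} with $N=p$. In the first case, take $k=3$ and
$a=5/4$, so that $r$ is of order $p$. In the second case, take
$a=1+2/\gamma$ and an integer $k>2a$, so that $r\ge p^{\gamma/2}/2$. Let
$N_i$ be the number of sets containing $i\in[d]$. Then
$\E\sum_iN_i^2\le2k^2p^2/d$. By Markov's inequality, there is a family $H$
with
$$
\sum_iN_i^2\le4k^2p^2/d\qquad\text{and}\qquad
K_D=[-1,1]^p\ \text{ for }D=\lfloor c(k,a)\,r\rfloor .
$$

\smallskip
2) Take $Q$, $\bar Q$ and $J$ from Lemma~\ref{lem:cover} with
$\delta=\gamma/3$, and let $\eta>0$ be a small constant fixed below. Write
$\dist_1$ for the distance in the $\ell_1$-norm. We claim that, for small
$c$ and large $p$,
\begin{equation} \label{eq:near}
\E_x\,\dist_1(\beta(x)\circ v,Q)\le2\eta p\qquad\text{for all }v\in[-1,1]^p .
\end{equation}
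By convexity, it suffices to treat $v\in\{-1,1\}^p$. Let
$f(x)=\dist_1(\beta(x)\circ v,Q)$. The assumption on $M$ allows us to apply
Theorem~\ref{thm:main}, so $(1-\eta)\beta(x)\circ v\in\bar Q$ for at least
half of all $x$. For such $x$, some point $b$ of some set
$\beta(z_j)\circ Q$ satisfies $b'(\beta(x)\circ v)\ge(1-\eta)p$. This means
that $\|b-\beta(x)\circ v\|_1\le\eta p$, and so $f(x\circ z_j)\le\eta p$.
Hence $\P(f\le\eta p)\ge1/(2J)$. Changing $x_i$ alters $f$ by at most
$2N_i$. The bounded differences inequality now gives
$$
\E f\le\eta p+kp\sqrt{8\log(2J)/d},
$$
which proves \eqref{eq:near}.

\smallskip
3) For $h>0$, let $g^h$ be the componentwise projection of $g$ onto $[0,h]$,
and let $v(g)=(1,\dots,1)'-2g^h/h$. Put
$\rho(x)^2=\E_g\,\dist(\beta(x)\circ v(g),Q)^2$. Within the cube we have
$\dist^2\le2\,\dist_1$. By \eqref{eq:near} and Markov's inequality,
$\rho(x)^2\le4\eta p/\delta$ with probability at least $1-\delta$.

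If $Q-\beta(x)\subseteq\mD_x$, then $\mD_x$ contains $\frac h2(Q-\beta(x))$.
Since $\frac h2(\beta(x)\circ v(g)-\beta(x))=-\beta(x)\circ g^h$, we obtain
$$
\sqrt{p-\sd(\mD_x)}
=\big(\E\,\dist(-\beta(x)\circ g,\mD_x)^2\big)^{1/2}
\le\big(\E\|g-g^h\|_2^2\big)^{1/2}+h\rho(x)/2 .
$$
The ratio $\E\|g-g^h\|_2^2/p$ does not depend on $p$ and tends to $1/2$ as
$h\to\infty$. Choose first $h$ and then $\eta$, depending only on $\gamma$,
such that $\sd(\mD_x)\ge(1-\gamma)p/2$ with probability at least
$1-2\delta$. For these $x$, (F1) with $t=\gamma p/2$ shows that the
probability of identifiability tends to zero uniformly. In total, it is at
most $2\gamma/3+o(1)$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:sampling}}

\begin{proof}[Proof of Corollary~\ref{cor:sampling}]
Fix sets $S_i$ for which the conclusion of Lemma~\ref{lem:xor} holds. For
each $\sigma$ there is $v\in K_D$ with $v_{S_i}=\sigma_i$ for all $i$, where
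$D$ is of order $r$. If $c$ is small, Theorem~\ref{thm:main} gives
$(1-\gamma)\beta(x)\circ v\in Q$ with probability at least $1-\gamma/2$. The
sampled entries of this point are $(1-\gamma)x^{S_i}\sigma_i$, and the signs
$x^{S_i}\sigma_i$ are again uniform and independent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
By Lemma~\ref{lem:xor}, there is a family $H$ of $p=6d$ triples with
$K_D=[-1,1]^p$ for some $D$ of order $d$. For uniform signs $\sigma$,
$$
\E\max_x\sigma'\beta(x)\le\sqrt{2pd\log2}<p/2,
$$
so $\sigma/2\notin K_\infty$ for some $\sigma$. By invariance, no point
$\beta(x)\circ\sigma/2$ lies in $K_\infty$. Theorem~\ref{thm:main} therefore
forces the size of $K_\infty$ to be at least $\exp(cd/\log^2d)$.

Consider sign vectors $(x_0,x,b,u)$ of length $1+d+2p=13d+1$. For a triple
$S$, the equation $\sum_{i\in S}x_i-b_S-2u_S=0$ has a solution
$u_S\in\{-1,1\}$ exactly when $b_S=x^S$. The sum over $S\in H$ of the
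squared left-hand sides is an affine function of the pairwise products, and
its zero set is a face of the cut polytope on $13d+1$ vertices. The
coordinates $x_0b_S=(x_0x)^S$ project this face onto $K_\infty$. A
description of size $M$ of the cut polytope thus yields one of size $M+2p+2$
of $K_\infty$. Since smaller cut polytopes are projections of larger ones,
the bound holds for every large number of vertices.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Amelunxen et~al.(2014)]{ALMT}
D.~Amelunxen, M.~Lotz, M.~B. McCoy and J.~A. Tropp. Living on the edge:
phase transitions in convex programs with random data. \emph{Inf.
Inference} 3, 2014.

\bibitem[Barak and Moitra(2016)]{BM}
B.~Barak and A.~Moitra. Noisy tensor completion via the sum-of-squares
hierarchy. \emph{COLT}, 2016.

\bibitem[Bri\"et et~al.(2015)]{BDP}
J.~Bri\"et, D.~Dadush and S.~Pokutta. On the existence of 0/1 polytopes with
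high semidefinite extension complexity. \emph{Math. Program.} 153, 2015.

\bibitem[Brown-Cohen and Raghavendra(2020)]{BR}
J.~Brown-Cohen and P.~Raghavendra. Extended formulation lower bounds for
refuting random CSPs. \emph{SODA}, 2020.

\bibitem[Chandrasekaran and Jordan(2013)]{CJ}
V.~Chandrasekaran and M.~I. Jordan. Computational and statistical tradeoffs
via convex relaxation. \emph{Proc. Natl. Acad. Sci. USA} 110, 2013.

\bibitem[Chandrasekaran et~al.(2012)]{CRPW}
V.~Chandrasekaran, B.~Recht, P.~A. Parrilo and A.~S. Willsky. The convex
geometry of linear inverse problems. \emph{Found. Comput. Math.} 12, 2012.

\bibitem[Eskenazis and Ivanisvili(2020)]{EI}
A.~Eskenazis and P.~Ivanisvili. Polynomial inequalities on the Hamming cube.
\emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[Graczyk et~al.(2023)]{GSST}
P.~Graczyk, U.~Schneider, T.~Skalski and P.~Tardivel. A unified framework
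for pattern recovery in penalized and thresholded estimation and its
geometry. arXiv:2307.10158, 2023.

\bibitem[Grigoriev(2001)]{Gri}
D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus
proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.

\bibitem[Hopkins et~al.(2017)]{HKPRSS}
S.~B. Hopkins, P.~K. Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and
D.~Steurer. The power of sum-of-squares for detecting hidden structures.
\emph{FOCS}, 2017.

\bibitem[Kothari et~al.(2017)]{KMR}
P.~K. Kothari, R.~Meka and P.~Raghavendra. Approximating rectangles by
juntas and weakly-exponential lower bounds for LP relaxations of CSPs.
\emph{STOC}, 2017.

\bibitem[Lee et~al.(2015)]{LRS}
J.~R. Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of
semidefinite programming relaxations. \emph{STOC}, 2015.

\bibitem[Mu et~al.(2014)]{MHWG}
C.~Mu, B.~Huang, J.~Wright and D.~Goldfarb. Square deal: lower bounds and
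improved relaxations for tensor recovery. \emph{ICML}, 2014.

\bibitem[Oymak et~al.(2015)]{OJFEH}
S.~Oymak, A.~Jalali, M.~Fazel, Y.~C. Eldar and B.~Hassibi. Simultaneously
structured models with application to sparse and low-rank matrices.
\emph{IEEE Trans. Inform. Theory} 61, 2015.

\bibitem[Potechin and Rajendran(2022)]{PR}
A.~Potechin and G.~Rajendran. Sub-exponential time sum-of-squares lower
bounds for principal components analysis. \emph{NeurIPS}, 2022.

\bibitem[Riesz and Sz.-Nagy(1955)]{RN}
F.~Riesz and B.~Sz.-Nagy. \emph{Functional Analysis}. Ungar, 1955.

\bibitem[Schoenebeck(2008)]{Sch}
G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs.
\emph{FOCS}, 2008.

\bibitem[Song and Parrilo(2023)]{SP}
D.~Song and P.~A. Parrilo. On approximations of the PSD cone by a polynomial
number of smaller-sized PSD cones. \emph{Math. Program.} 198, 2023.

\bibitem[Vershynin(2018)]{Ver}
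R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University
Press, 2018.

\bibitem[Weissler(1979)]{Wei}
F.~B. Weissler. Two-point inequalities, the Hermite semigroup, and the
Gauss--Weierstrass semigroup. \emph{J. Funct. Anal.} 32, 1979.

\end{thebibliography}

\end{document}
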